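\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}[2]{\langle #1,#2\rangle}

\title{The Optimal Time-Space Trade-off for Triangulation\\ and Shortest Paths in a Simple Polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simple polygon with $n$ vertices is stored in a read-only memory, and an algorithm may use $O(s)$ words of workspace and a write-only output stream. We determine the time complexity of three problems in this model: (1) the shortest path between two points, (2) the shortest path tree from a point, and (3) triangulation. For every fixed $\eps>0$ and all $\log^{1+\eps}n\le s\le n$, the optimal expected time for each of them is $\Theta(n\log n/\log s)$. The lower bound is unconditional, and it holds for randomized algorithms that report the output in any order. The matching Las Vegas algorithms improve on trade-offs of the form $O(n^2/s)$. In particular, a simple polygon can be triangulated in linear time if and only if the workspace has size $n^{\Omega(1)}$, and then this can be done deterministically.
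\end{abstract}

\section{Introduction}
Triangulations and shortest paths in a simple polygon can be computed in linear time, but the classical algorithms store a structure as large as the polygon. A basic question is how much time must be paid when this memory is not available. An answer has two halves: an algorithm for each amount of memory, and a proof that no algorithm does better. So far, work on simple polygons has dealt with the first half.

We use the standard model for this question. The input lies in a read-only array with random access, and the output goes to a stream that cannot be read back. An \emph{$s$-workspace algorithm} has $O(s)$ further words that it can read and write, where $1\le s\le n$. A word holds a coordinate, a pointer or a counter. Our lower bound uses integer coordinates and words of $O(\log n)$ bits. Our algorithms work in that setting as well as on the real RAM. Logarithms are to base $2$.

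\subsection{Previous Work}
With linear workspace, Chazelle~\cite{chazelle} triangulates a simple $n$-gon in $O(n)$ time; Dallant and Iacono~\cite{di} recently simplified his algorithm. Given a triangulation, Guibas et al.~\cite{ghlst} find a shortest path tree in $O(n)$ time. For smaller workspace, the best published bounds that we know of are the following; see also the survey~\cite{survey}.
\begin{itemize}
\item \textbf{Shortest path between two points:} Asano et al.~\cite{amrw} gave an $O(n^2)$-time algorithm with constant workspace. The time $O(n^2/s)$ was obtained first after quadratic preprocessing~\cite{abbkmrs}, then in expectation for $s=O(n/\log^2n)$ by Har-Peled~\cite{hp}, and finally deterministically for all $s$ by Oh and Ahn~\cite{oa}. The last result rests on an $O(n^2/s)$-time algorithm for a \emph{balanced subdivision}, which has $O(\min\{s,n/s\})$ subpolygons of size $O(\max\{s,n/s\})$.
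\item \textbf{Shortest path tree:} Improving on Aronov et al.~\cite{aronov}, Oh and Ahn~\cite{oa} obtained $O(n^2/s+(n^2\log n)/s^c)$ expected time for any constant $c$.
\item \textbf{Triangulation:} The algorithm of Aronov et al.~\cite{aronov}, run with the shortest path algorithm of~\cite{oa}, takes $O(n^2/s)$ time.
\end{itemize}
Faster algorithms are known in special cases. A monotone polygon can be triangulated in $O(n\log_s n)$ time~\cite{ak}. Chan and Chen~\cite{cc} compute the convex hull of points sorted by abscissa in $O(n\log_r n)$ expected time with $O(r\log_r n)$ words. Barba et al.~\cite{stack} give trade-offs for algorithms whose memory is a stack.

Sorting requires a time-space product of $\Omega(n^2)$~\cite{bc,beame}, and this carries over to problems on unsorted point sets. To our knowledge, no superlinear lower bound was known for any of the three problems above, even for constant workspace.

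\subsection{Our Results}
We prove the following for all three problems, and also for the vertical decomposition.
\begin{itemize}
\item \textbf{A lower bound:} Every randomized $s$-workspace algorithm needs
\[\Omega\Big(\frac{n\log n}{\log s+\log\log n}\Big)\]
expected time (Theorem~\ref{thm:lower}). Only the accesses to the input are counted. The bound also holds for the convex hull of sorted points, so the algorithm of Chan and Chen is optimal for $r\ge\log^{\eps}n$.
\item \textbf{Matching algorithms:} For $s\ge\log n$, there are $s$-workspace algorithms that are always correct and take
\[O\Big(\frac{n\log n}{\log(2s/\log n)}\Big)\]
expected time (Theorem~\ref{thm:upper}). Their main tool computes a balanced subdivision in $O(n)$ expected time (Corollary~\ref{cor:balanced}).
\end{itemize}
The bounds agree for $s\ge\log^{1+\eps}n$, and they differ by a factor $O(\log\log n)$ for all $s\ge\log n$. For $s=o(\log n)$ we prove only the lower bound.

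The lower bound comes from a polygon in which obstacles of many different sizes may be hidden. Before an algorithm reports anything about a portion of the boundary, it must search that portion for an obstacle of the corresponding size. It cannot remember the outcomes of many searches, so it has to read much of the polygon again for every size. For one size we use a union bound over memory states, as Borodin and Cook~\cite{bc} do. Charging each read to one node of a tree is in the spirit of P\u{a}tra\c{s}cu and Demaine~\cite{pd}.

To meet this bound, an algorithm must split a polygon into $s^{\Omega(1)}$ independent subproblems in linear time, as Chan and Chen do for sorted points. Our splitting procedures use several known ideas. We combine the sampling method of Aldous~\cite{aldous} for local search with the randomized optimization technique of Chan~\cite{chan} to find one good chord. We let short subchains propose further chords, as in~\cite{chazelle,di}. For shortest paths we compute the edges that cross the chords, as Oh and Ahn do. We find them by running Clarkson's algorithm~\cite{clarkson} on whole subpolygons; Har-Peled~\cite{hp} earlier used whole chains as constraints in a similar way.

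\section{Preliminaries}\label{sec:prelim}
Let $P$ be a simple polygon whose $n$ vertices are given in their order along the boundary $\bd P$. The vertices and the one or two query points are the \emph{input points}. We assume that no two of them have the same abscissa and that no three are collinear. The polygons of our lower bound also satisfy this assumption. We write $\pi(a,b)$ for the shortest path from $a$ to $b$ in $P$.

A \emph{room} is a bounded face of a connected plane straight-line graph, for example the interior of a simple polygon. Its boundary is a closed walk, which may use both sides of an edge. Boundary points are understood as positions on this walk, and the side of the walk that faces the room is its \emph{inner side}. The \emph{size} of a room is the length of the walk. We store a room as a list of \emph{parts}, each of which is a segment or a subchain of $\bd P$ and takes $O(1)$ words. Rooms have $O(1)$ parts unless we say otherwise. A \emph{scan} is a pass over the boundary in linear time with $O(1)$ words.

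A \emph{chord} of a room is a maximal vertical segment whose relative interior lies in the room. A \emph{wall} is a chord with a vertex as an endpoint. The walls form the \emph{vertical decomposition} of the room into trapezoids. A vertical segment is \emph{generic} if its abscissa differs from those of all vertices already present. The vertical segments that we add in Section~\ref{sec:subdivision} are generic. As a result, in every room that we use, the number of vertices on a vertical line is bounded by an absolute constant.

A generic abscissa is kept symbolically, as the abscissa of a vertex plus a new infinitesimal. The infinitesimals have different orders of magnitude, so only their ranking is stored. Every point that we construct is the intersection of two lines, each of which is axis-parallel or passes through two input points. Thus words of $O(\log n)$ bits suffice when the input coordinates have that length.

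The \emph{trapezoid tree} of a room is defined as follows. Its nodes are the connected components of the union of the vertices, the walls and the vertical edges. Each trapezoid is an edge of the tree, and joins the nodes that contain its left and right sides. This is a tree because every trapezoid separates the room. There is an absolute constant $d\ge2$ such that each node has at most $d$ vertices and degree at most $d$. With $O(1)$ scans we can find the node of a vertex, the trapezoids at a node, or the two nodes of a trapezoid. The \emph{median} of three vertices is the node common to the three tree paths between their nodes.

The following lemma extends the blockwise ray shooting of~\cite{oa} to arbitrary directions.

\begin{lemma}\label{lem:rays}
Given $q$ rays and a subchain of $\bd P$ with $m$ edges, we can find the first point of the chain on each ray in $O(m+q\log q)$ time using $O(q^2)$ words.
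\end{lemma}
\begin{proof}
Process the chain in blocks of at most $q^2$ edges. Enclose a block in a box and join its leftmost and rightmost vertices to the box, which gives two simple polygons. In linear time and space we triangulate them~\cite{chazelle} and prepare them for point location~\cite{kirk} and ray shooting~\cite{ghlst} in logarithmic time. Each ray is then traced in $O(1+\log q)$ time, and we keep its nearest hit over all blocks.
\end{proof}

\section{The Lower Bound}\label{sec:lower}
In this section, a step of an algorithm reads one input word, or writes one output word, or does neither. It may also change the workspace in an arbitrary, possibly random, way. The output is a list of items of $O(1)$ words each, in any order. We regard the item that is being written as a part of the workspace.

\subsection{The Hard Polygons}
We use integers $B\ge4$ and $L\ge2$, a multiple $N$ of $B^L$, and a probability $\rho$. Their values are set in Section~\ref{sec:count}.

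\paragraph{The random choices.}
We call $0,\ldots,N-1$ the \emph{positions}. For $1\le j\le L$, we split them into intervals of $B^j$ positions, the \emph{blocks} of level $j$. A block of level $j+1$ has $B$ \emph{children} of level $j$. Independently of all other blocks, each block is \emph{active} with probability $\rho$, and an active block \emph{chooses} one of its positions uniformly at random.

A position of a block $u$ is \emph{free in $u$} if it lies in no active block of a lower level. If $u$ chooses a position $x$ that is free in $u$, then $u$ has an \emph{umbrella} at $x$. There is at most one umbrella at each position. A position is \emph{covered} if it lies in a block that has an umbrella. It is \emph{clear} if, at every level, its own block and the two nearest blocks on each side are all inactive. A clear position is free in every block that contains it.

\paragraph{The polygon.}
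Let $\pt{t}{h}$ denote the point $(t,h-t^2)$, and call $h$ its \emph{height}. The polygon consists of a chain from $p=\pt{0}{0}$ to $q=\pt{10N}{0}$ and an apex $o=(5N,2000N^3)$ adjacent to $p$ and $q$. Each position $x$, in order, contributes seven vertices to the chain. The first is $c_x=\pt{10x+2}{0}$. If there is no umbrella at $x$, the others are $\pt{10x+i}{0}$ for $i=3,\ldots,8$. Suppose that a block $u$ has an umbrella at $x$, and let $l=10\min u$ and $W=10|u|$. Then the other six vertices are
\begin{gather*}
\pt{10x+4}{0},\quad \pt{10x+4}{W^2},\quad \pt{l+1}{2W^2},\\
\pt{l+W-1}{2W^2},\quad \pt{10x+6}{W^2},\quad \pt{10x+6}{0}.
\end{gather*}
They form a vertical \emph{stem} of two edges and a \emph{canopy} of three edges that spreads over the whole block. Thus an umbrella affects the geometry of all of $u$, but it is stored at a single position.

We say that an output item \emph{certifies} $x$ in the following cases. For the shortest path from $p$ to $q$, the item is an edge incident to $c_x$. For a triangulation or the shortest path tree from $o$, it is the edge $oc_x$ or a triangle with this side. For the vertical decomposition, it states that the upward wall of $c_x$ ends on $op$ or $oq$.

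\begin{lemma}\label{lem:hard}
The polygon is simple. For each of the four problems, a correct output certifies every clear position and no covered position.
\end{lemma}
\begin{proof}
Along a segment of horizontal extent at most $W$, the height is at most the linear interpolation of the heights of the endpoints, and it falls short of it by at most $W^2/4$. Hence a canopy has heights in $[3W^2/4,2W^2]$, and its top edge passes above the top of its stem. The umbrellas of lower levels have heights at most $W^2/8$, and the edges of the chain outside the umbrellas have heights at most $0$. Umbrellas of one level have disjoint ranges of abscissae. No stem of a higher level stands in an active block. So the chain is simple.

The ordinates of the chain lie in $[-100N^2,200N^2]$. Within this range, the abscissa changes by at most $3/4$ along a segment from $p$, $q$ or $c_x$ to $o$. Hence the chain lies between the lines $op$ and $oq$, the polygon is simple, and $\pi(p,q)$ is the upper convex hull of the chain. If $x$ is covered, then $c_x$ lies strictly below the top edge of a canopy, and $oc_x$ crosses this edge. So $x$ is not certified.

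Let $x$ be clear and $t_0=10x+2$. The tangent to the parabola $y=-t^2$ at $c_x$ has height $(t-t_0)^2$ at abscissa $t$. A vertex of an umbrella with parameter $W$ has $|t-t_0|\ge2W$ and height at most $2W^2$. Therefore all vertices of the chain other than $c_x$ lie strictly below the tangent. It follows that $c_x$ is on the upper hull and that its upward wall misses the chain. The triangles at $c_x$ have angles less than $180^\circ$, so every triangulation has a diagonal from $c_x$ to a vertex above the tangent. This vertex is $o$. In particular $o$ sees $c_x$, and $oc_x$ belongs to the shortest path tree.
\end{proof}

For general position, move the $i$th vertex by $\delta\cdot(i,i^2)$ and scale by $1/\delta$, where $1/\delta$ is a sufficiently large fixed power of $N$ (compare~\cite{ec}). The orientation determinant of three moved vertices is a quadratic polynomial in $\delta$ with polynomially bounded integer coefficients and a nonzero leading coefficient. So it is nonzero, and it keeps its sign if it was nonzero before. The abscissae become distinct as well. Lemma~\ref{lem:hard} remains true, and the coordinates are integers of $O(\log N)$ bits.

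\subsection{Counting the Reads}\label{sec:count}
Consider an $s$-workspace algorithm that, on every polygon with at most $n$ vertices, is correct with probability at least $2/3$ and takes at most $T$ expected steps. We may assume $T\le n^2$. We stop the algorithm after $10T$ steps, and it remains correct with probability more than $1/2$. A \emph{state} consists of the workspace and the number of the current step. There are at most $2^S$ states, where $\log n\le S=O(s\log n)$. We set
\[
\rho=\frac1{200\log n},\qquad k=\Big\lceil\log n+\frac{4(2S+2)}{\rho}\Big\rceil,\qquad B=4k,\qquad L=\Big\lfloor\log_B\frac{n-3}{7}\Big\rfloor .
\]
Let $N$ be the largest multiple of $B^L$ that is at most $(n-3)/7$. Then $N=\Theta(n)$ and $\log B=O(\log s+\log\log n)$. If $L<2$, the bound that we want is $\Omega(n)$, which follows from the size of the output. So let $L\ge2$.

By averaging, we fix the random bits of every step so that the algorithm is correct on our random polygon with probability more than $1/2$. Now any state and any input determine a run.

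Consider the run from a state $\sigma$. A block $u$ is \emph{rash} in this run if the run certifies a position of $u$ and, when it first does so, at least $|u|/4$ positions are free in $u$ and have not been read by the run. Here, reading a position means reading a word of one of its seven vertices.

\begin{lemma}\label{lem:rash}
Fix a state $\sigma$ and a block $v$ of level at least $2$. The probability that at least $k$ children of $v$ are rash in the run from $\sigma$, and that no rash child of $v$ has an umbrella, is at most $(1-\rho/4)^{k-L}$.
\end{lemma}
\begin{proof}
Condition on the choices of all blocks other than the children of $v$. At most $L$ children contain a position chosen by a block of a higher level. Condition on their choices too, and call the other children \emph{open}. The free positions of each child are now fixed, and so is the input outside the open children. The choices of the open children are independent. Reading a position $x$ of an open child $u$ reveals nothing if $x$ is not free in $u$. Otherwise it reveals only whether $u$ chose $x$.

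Follow the run, and whenever an open child $u$ becomes rash, reveal its choice. At that moment, either the umbrella of $u$ has been read, or all that is known about $u$ is that it chose none of the free positions read so far. In the second case, the conditional probability that it chose one of the unread free positions is at least $\rho/4$. So, given the past, $u$ has no umbrella with probability at most $1-\rho/4$. The event of the lemma requires this outcome at least $k-L$ times in a row.
\end{proof}

\begin{lemma}\label{lem:reads}
On some input, the algorithm performs at least $(L-1)N/8$ reads.
\end{lemma}
\begin{proof}
There are at most $2^SN\le2^{2S}$ pairs $(\sigma,v)$, and $L\le\log n$. So the event of Lemma~\ref{lem:rash} occurs for some pair with probability at most $2^{2S}e^{-2S-2}<1/5$. A position fails to be clear with probability at most $5L\rho\le1/40$. By Markov's inequality, more than $N/8$ positions fail to be clear with probability at most $1/5$. Hence there is an input on which neither of these happens and the algorithm is correct. We fix this input.

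For a block $v$ with a certified position, let $t(v)$ be the first step that certifies a position of $v$. Consider the run from the state just before step $t(v)$. By Lemma~\ref{lem:hard}, no block with a certified position has an umbrella. So fewer than $k=B/4$ children of $v$ are rash in this run. We call these children \emph{bad}.

Fix a level $j<L$. The bad blocks of this level contain at most $N/4$ positions. The blocks in which less than half of the positions are clear also contain at most $N/4$ positions. Let $u$ be any other block of level $j$, and let $v$ be its parent. Both contain clear positions, so $t(u)$ and $t(v)$ are defined. At least $|u|/2$ positions are free in $u$, and $u$ is not bad. Thus at least $|u|/4$ positions of $u$ are read strictly between the steps $t(v)$ and $t(u)$. We charge these reads to $u$. In total, at least $N/8$ reads are charged to level $j$.

No read is charged twice. Indeed, the blocks that contain a given position are nested, and $t(\cdot)$ does not decrease from a block to its child. So their time intervals are disjoint.
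\end{proof}

Thus $10T\ge(L-1)N/8$, and we have the following theorem.

\begin{theorem}\label{thm:lower}
Let $1\le s\le n$. Suppose that a randomized $s$-workspace algorithm computes, with probability at least $2/3$, one of the following in a simple polygon with at most $n$ vertices: the shortest path between two points, the shortest path tree from a point, a triangulation, or the vertical decomposition. Then its worst-case expected time is $\Omega(n\log n/(\log s+\log\log n))$.
\end{theorem}

\begin{corollary}
The same bound holds for reporting the convex hull of $n$ points sorted by abscissa.
\end{corollary}
\begin{proof}
Take $p$, $q$, and for each position $x$ the points $c_x$ and $\pt{10x+5}{h}$, where $h=2W^2$ if there is an umbrella with parameter $W$ at $x$, and $h=0$ otherwise. A clear position gives a hull vertex $c_x$ as before. Let $x$ be covered by an umbrella with parameter $W$. On the side of $c_x$ away from the raised point of this umbrella, there is a point of height $0$ at horizontal distance at most $10$. The line through it and $c_x$ has height at most $W(W+10)<2W^2$ at the raised point. So $c_x$ is not on the upper hull. It is not on the lower hull either, since it lies above $pq$. Lemmas~\ref{lem:rash} and~\ref{lem:reads} apply without change.
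\end{proof}

\section{Balanced Subdivision in Linear Time}\label{sec:subdivision}
We first compute one median in linear expected time. Then we use medians in small rooms to find many chords at once.

\subsection{Computing a Median}
Let $R$ be a room of size $m$, and let $\mu$ be the median of three distinct vertices $a,b,c$. Let $\kappa$ be a large constant. In this subsection, only bounds written as $O_\kappa(\cdot)$ hide a dependence on $\kappa$. We \emph{mark} $a,b,c$, the ends of the parts, and every $\lceil m/\kappa\rceil$th vertex. The $K=O(\kappa)$ marks split $\bd R$ into \emph{arcs} of size $O(m/\kappa)$.

Root the trapezoid tree at the unknown node $\mu$. For any generic chord, $\mu$ lies on the side that has at least two of $a,b,c$, and we can read this off from the endpoints of the chord. So with $O(1)$ scans we can test whether a node is $\mu$, find the trapezoid that leads to its parent, and compute its \emph{weight}, the number of marks in its subtree. A \emph{key node} is a node that contains a mark or has marks in the subtrees of two children. The root is a key node. A \emph{jump} moves from a key node to its nearest proper ancestor that is a key node. It increases the weight.

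\begin{lemma}\label{lem:jump}
A jump takes $O_\kappa(m)$ time plus an expected number $O(\log\kappa)$ of median computations in rooms of size $O(m/\kappa)$. The number of parts of these rooms is bounded by an absolute constant.
\end{lemma}
\begin{proof}
Let $w$ be a generic chord in the trapezoid that leads to the parent, and let $R'$ be the side of $w$ that contains $\mu$. Let $\Gamma$ be the subwalk of $\bd R'$ that extends from $w$ in both directions up to the first mark. The generic chords of $R'$ that separate $w$ from all marks of $R'$ are those on the tree path from $w$ to the next key node. It suffices to find where this family of chords ends.

A \emph{lid} is a generic vertical segment that joins a point of $\Gamma$ before $w$ to a point of $\Gamma$ after $w$, with the following property. Together with the subwalk between these points, it bounds a room that lies on the inner side of $\Gamma$ and is disjoint from $\Gamma$. This room is the \emph{pocket} of the lid. A lid \emph{avoids} a set if its pocket is disjoint from that set. The chords that we are interested in are exactly the lids that avoid all arcs.

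Let $Z$ be an arc or the empty set. We find the lids that avoid $Z$ as follows. Enclose $\Gamma\cup Z$ in a box, and make the resulting plane graph connected by adding at most two generic vertical segments, each joining two different components. Let $R_Z$ be the face on the inner side of $w$. It has size $O(m/\kappa)$ and $O(1)$ parts, and we find them by $O(1)$ scans. An added segment cannot enter the pocket of a lid that avoids $Z$. This is because it has an endpoint on $Z$ or on the box, outside the closed pocket, and it crosses neither $\Gamma$ nor the vertical lid.

Let $\Gamma_Z$ be the maximal subwalk of $\Gamma$ around $w$ that is also a subwalk of $\bd R_Z$. By the last observation, the lids that avoid $Z$ are exactly the generic chords of $R_Z$ that separate $w$ from both ends of $\Gamma_Z$. They fill the tree path from $w$ to the median of these two ends and an endpoint of $w$. So one median computation in $R_Z$ gives the outermost such lid, placed infinitesimally close to the median.

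The case $Z=\emptyset$ shows that all pockets are nested. We start with the outermost lid and consider the arcs in random order. If an arc $Z$ meets the current pocket, we replace the current lid by the outermost lid that avoids $Z$. No arc touches $\Gamma$ from the inner side. Hence $Z$ meets the pocket if and only if it crosses the lid or lies entirely in the pocket, which we test by scans. A replacement occurs at the $i$th arc only if this arc has a strictly smaller outermost pocket than all earlier arcs. This has probability at most $1/i$, so the expected number of replacements is $O(\log\kappa)$.
\end{proof}

\begin{lemma}\label{lem:median}
We can compute the median of three vertices of a room of size $m$ in $O(m)$ expected time using $O(\log m)$ words.
\end{lemma}
\begin{proof}
Let $h=\lceil\log K\rceil$ and $t=\lceil\sqrt K\rceil$. Draw $t$ marks independently and uniformly, and make $h$ jumps from the node of each, stopping early at $\mu$. From the heaviest node visited, jump until $\mu$ is reached.

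Every key node is reached within $h$ jumps from the node of some mark. Indeed, a key node without a mark is reached in one jump from at least two key nodes, and one of them has at most half its weight. List the key nodes by decreasing weight. Each mark leads to at most $h+1$ visited nodes, so at least $j/(h+1)$ marks lead to one of the first $j$ nodes of the list. If we draw such a mark, the last phase makes fewer than $j$ jumps. The expected number of jumps in the last phase is therefore at most
\[\sum_{j\ge1}\exp\Big(-\frac{jt}{(h+1)K}\Big)\le\frac{(h+1)K}{t}.\]
In total we make $O(\sqrt\kappa\log\kappa)$ jumps in expectation. By Lemma~\ref{lem:jump}, the expected time satisfies
\[T(m)\le C\sqrt\kappa\,\log^2\kappa\cdot T(Cm/\kappa)+O_\kappa(m)\]
for a constant $C$ independent of $\kappa$. Rooms of size $O_\kappa(1)$ are handled directly. For large $\kappa$ we get $T(m)=O(m)$. The recursion has depth $O(\log m)$ and stores $O_\kappa(1)$ words per level.
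\end{proof}

\subsection{Subdivision in Rounds}
Let $Q$ be a room of size $m$, let $k$ be a parameter, and let $\Delta=\lceil m/k\rceil$. We mark the ends of the parts and every $\Delta$th vertex. We insert generic chords, called \emph{cuts}, which split $Q$ into \emph{faces}. An \emph{arc} of a face is a maximal portion of $\bd Q$ on its boundary that has no mark in its interior. Two arcs are \emph{adjacent} if they are consecutive around the face, possibly with a cut between them. A face with $t$ arcs has at most $2t$ parts and size $O(t\Delta)$. It is \emph{large} if $t\ge\omega$, where $\omega=8d+1$.

In one round we insert many cuts into every large face. The next lemma proposes a cut by looking only at a few arcs.

\begin{lemma}\label{lem:propose}
Given $\omega$ consecutive arcs of a face $F$, we can find a point on one of them such that the chord of $F$ from this point is generic and joins two distinct nonadjacent arcs. This takes $O(1)$ scans and median computations in a room of size $O(\Delta)$ with $O(1)$ parts.
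\end{lemma}
\begin{proof}
Take the walk formed by the given arcs and the cuts between them. Enclose it in a box and join it to the box by a generic vertical segment. This segment touches the inner side of at most one arc. So there are $h=4d$ consecutive arcs $X_1,\ldots,X_h$ that, with the cuts between them, form a subwalk of the boundary of one room $R$ of this graph. Let $z_i$ be the first point of $X_i$.

The trapezoid tree of $R$ has a node such that each branch at this node contains at most $h/2$ of the points $z_i$. We can take it to be the node of some $z_i$ or the median of three of them, so we find it by trying all of these. Some branch contains at least $(h-d)/d=3$ of the points. A generic chord $g$ in the first trapezoid of this branch has at least three of the points on each side.

The chord $g$ has an endpoint $y$ on some $X_i$ with $1<i<h$, since otherwise one side would contain no points other than $z_1$ and $z_h$. Its other endpoint is not on $X_{i-1}$, $X_i$ or $X_{i+1}$, since otherwise one side would contain at most one point. We return $y$. If the chord of $F$ from $y$ ended on one of these three arcs, it would also be a chord of $R$. It would then be equal to $g$, a contradiction.
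\end{proof}

In a large face with $t$ arcs, we apply the lemma to $\lfloor t/\omega\rfloor$ disjoint groups of consecutive arcs. We find the other endpoints of all proposed chords by applying Lemma~\ref{lem:rays} to each arc. For each pair of arcs joined by a proposed chord, we insert one such chord. We repeat these rounds until no face is large. The final faces are the \emph{pieces}.

\begin{lemma}\label{lem:rounds}
The sum, over all rounds, of the numbers of arcs of the large faces is $O(k)$.
\end{lemma}
\begin{proof}
Consider a large face with $t$ arcs. A pair of arcs is proposed at most twice, so we insert $D\ge t/(4\omega)$ cuts. Regard the arcs as the vertices of a convex $t$-gon. The cuts become $D$ distinct noncrossing diagonals. The new faces correspond to the regions of this dissection, and their arcs to the corners of the regions. So their numbers of arcs satisfy $t_i\ge3$ and $\sum_i(t_i-3)=t-3-D$. Hence the sum of $t-3$ over the large faces is multiplied by at most $1-1/(4\omega)$ in each round. Initially it is $O(k)$.
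\end{proof}

A face with $t$ arcs costs $O(t\Delta+t^2\log t)$ expected time and receives at most $t$ cuts. Therefore we have the following theorem.

\begin{theorem}\label{thm:subdivide}
Given a room of size $m$ and an integer $k\ge1$, we can compute $O(k)$ generic chords that split the room into pieces of size $O(m/k+1)$, in $O(m+k^3)$ expected time using $O(k^2+\log m)$ words. The number of parts of each piece is bounded by an absolute constant.
\end{theorem}

Applying the theorem to depth three with $k=\lceil\min\{s,n/s\}^{1/3}\rceil$ gives a subdivision with the parameters of Oh and Ahn.

\begin{corollary}\label{cor:balanced}
For $s\ge\log n$, a balanced subdivision of a simple $n$-gon can be computed in $O(n)$ expected time using $O(s)$ words.
\end{corollary}

Once the pieces are known, a median computation reduces in $O(k)$ time to one inside a single piece. This is the piece none of whose cuts has two of the three vertices behind it. A vertex outside the piece is replaced by an endpoint of the cut behind which it lies. This observation also removes the randomness when the workspace is large.

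\begin{lemma}\label{lem:det}
For fixed $\delta>0$, the time bounds of Lemma~\ref{lem:median} and Theorem~\ref{thm:subdivide} can be achieved deterministically with $O(n^\delta)$ additional words.
\end{lemma}
\begin{proof}
Only the median computations are randomized. If $m\le n^\delta$, we copy the room into the workspace, separate coinciding sides symbolically, and compute its vertical decomposition in linear time~\cite{chazelle}. Otherwise we subdivide it with $k=\lceil n^{\delta/3}\rceil$ and continue in one piece. By Lemma~\ref{lem:rounds}, the time satisfies $T(m)\le Ck\cdot T(Cm/k)+O(m)$ for a constant $C$. The recursion has depth $O(1/\delta)$, so $T(m)=O(m)$.
\end{proof}

\section{Applications}\label{sec:app}
All our algorithms have the same form. A subproblem consists of a simple subpolygon $Q$ of $P$ and $O(1)$ further words. The subpolygon has $O(1)$ parts, and all its vertices other than input points are convex. Let $r$ be at least a sufficiently large constant, and let $C$ be a sufficiently large constant. If the size $m$ of $Q$ is at most $r^C$, we copy $Q$ into the workspace and use the linear-time algorithms of~\cite{chazelle,ghlst}. Otherwise we apply a \emph{splitting procedure}. It produces $O(r)$ subproblems of size $O(m/r)$ each and of total size at most $m+O(r)$, in $O(m)$ expected time using $O(r^C+\log m)$ words. We solve these subproblems one after another. Since $m>r^C$, additive terms $r^{O(1)}$ in the time for splitting are harmless.

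\begin{lemma}\label{lem:recursion}
A problem that has a splitting procedure can be solved in $O(n+n\log n/\log r)$ expected time using $O(r^C+r\log n)$ words.
\end{lemma}
\begin{proof}
The recursion has depth $O(1+\log n/\log r)$ and stores $O(r)$ words per level. A split multiplies the size of a subproblem by at most $1+O(r/m)$ in total. Along a branch, the sizes $m>r^C$ decrease geometrically, so the product of these factors is $O(1)$. Thus each level has total size $O(n)$.
\end{proof}

For the vertical decomposition, Theorem~\ref{thm:subdivide} with $k=r$ is already a splitting procedure. We now give one for each of the other problems.

\subsection{Computing a Triangulation}
Here all vertices of $Q$ are vertices of $P$. We split $Q$ by removing $O(r)$ triangles of one particular triangulation $\mathcal T$ of $Q$.

\paragraph{The triangulation.}
For an edge $e$ of $Q$, let $V(e)$ be the set of vertices that have a wall ending in the interior of $e$. Their order by abscissa agrees with their order along $\bd Q$. If $V(e)\ne\emptyset$, then $e$ and the chain through $V(e)$ between the ends of $e$ bound a monotone polygon, the \emph{mountain} of $e$. It is covered by the trapezoids along $e$. The mountains partition $Q$: they arise by joining, in every trapezoid, the two vertices on its left and right sides~\cite{fm}.

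In the mountain of $e$, \emph{lower} means closer to the line through $e$, with ties broken by abscissa. For $v\in V(e)$, let $v^-$ and $v^+$ be the nearest vertices of the mountain to the left and to the right of $v$ that are lower than $v$. The triangles $v^-vv^+$ triangulate the mountain, as one sees by repeatedly cutting off its highest vertex; compare~\cite{abbkmrs,ak}. These triangles, over all mountains, form $\mathcal T$.

\begin{lemma}\label{lem:mountain}
After $O(m+r^3)$ expected preprocessing time, we can answer each of the following queries for any edge $e$ in $O(r+m/r)$ expected time: (i) find the lowest vertex of $V(e)$ in a given portion of $\bd Q\setminus e$; (ii) find the nearest vertex of $V(e)$, before or after a given place, that is lower than a given vertex.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:subdivide} with $k=r$. The cuts that end on $e$ split $V(e)$ into consecutive groups, each in one piece. For every edge $e$ on which a cut ends, we store the first, the last and the lowest vertex of each group. There are $O(1)$ such groups per piece. We get the first and the last vertex from the trapezoids at the two ends of the portion of $e$ in the piece. Consider the vertical slab between these two vertices. Every vertex of $Q$ in this slab on the inner side of $e$ lies on or beyond the chain of the mountain. So the lowest of them belongs to the group, and one scan of the piece finds it.

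With this information, a query reduces in $O(r)$ time to at most two queries of the same kind, each inside one piece. We answer these by the same method, recursively, with a large constant in place of $r$. For a piece of size $m'$ the expected time satisfies $T(m')\le2T(m'/4)+O(m')$, so it is $O(m')$. The recursion uses $O(\log m')$ words.
\end{proof}

\paragraph{The splitting procedure.}
Mark every $\lceil m/r\rceil$th edge of $Q$ and every edge that is not an edge of $P$. Let $e_0,\ldots,e_k$ be the marked edges in order. For $1\le i<k$, the edges $e_0,e_i,e_{i+1}$ split the vertices of $Q$ into three runs. Exactly one triangle $\tau_i$ of $\mathcal T$ has a vertex in each run. Attach the marked edges as leaves to the dual tree of $\mathcal T$. Then the $\tau_i$ are the $k-1$ branching nodes of the subtree that connects these leaves.

We report the triangles $\tau_i$ and remove them. Each remaining subpolygon has at most two sides that are marked edges or sides of removed triangles. So it has at most four parts and size $O(m/r)$. It remains to find the triangles.

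\begin{lemma}
After the preprocessing of Lemma~\ref{lem:mountain}, each $\tau_i$ can be found in $O(r+m/r)$ expected time.
\end{lemma}
\begin{proof}
Put a temporary vertex at a generic point of each of $e_0,e_i,e_{i+1}$, and compute their median $\mu$ inside the appropriate piece. Every path in $Q$ between two of these points meets the connected set $\mu$. It follows that $\tau_i$ meets $\mu$. Otherwise $\mu$ would lie behind one side of $\tau_i$, and the points behind the other two sides could be joined without meeting $\mu$.

So $\tau_i=v^-vv^+$ lies in the mountain of an edge $e$ that is the top or the bottom of a trapezoid at $\mu$. There are $O(1)$ such edges. The run that contains $v$ lies strictly between $v^-$ and $v^+$. Hence it contains no end of $e$, and $v$ is the lowest vertex of $V(e)$ in it. We try every candidate edge and run, find $v$, $v^-$ and $v^+$ by Lemma~\ref{lem:mountain}, and test whether they lie in three different runs.
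\end{proof}

The only randomness in this splitting procedure is in the median computations, so Lemma~\ref{lem:det} applies to it.

\subsection{Computing the Edges That Cross the Cuts}\label{sec:cross}
Let $Q$ be subdivided into pieces, let $a$ and $b$ be input points in $Q$, and let $c$ be a cut that separates them. We want the edge of $\pi(a,b)$ that crosses $c$. We show that this edge is determined by $O(1)$ pieces, and we find them by sampling. Assume that $c$ has abscissa $0$ and that the path crosses it from left to right.

\paragraph{Gates.}
Consider the pieces that the path visits after $c$. We know them, in order, from the adjacency tree of the pieces. Each has an \emph{entry} cut, and each except the last has an \emph{exit} cut. We keep only those whose entry cut has nonnegative abscissa and is crossed from left to right.

Each kept piece has a list of \emph{gates}: its entry cut (unless this is $c$), then its walls that separate $c$ from $b$, in order, and then its exit cut or the point $b$. There is one exception. Two consecutive walls in this list may be the upper and the lower wall of one vertex $v$. We call $v$ a \emph{turn}; the path passes through $v$ and reverses its horizontal direction there. At the first turn in the piece, we replace the two walls by the point $v$ and end the list.

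All gates have positive abscissa, and consecutive gates of one piece lie on a common trapezoid. We define kept pieces and gates between $c$ and $a$ symmetrically, ordered away from $c$. The algorithm lists gates only in pieces of constant size.

\paragraph{The solution for a set of pieces.}
Let $U$ be a set of kept pieces. We always include the two pieces incident to $c$. On the side of $b$, concatenate the gates of the pieces of $U$ in order, and append the point $(1,0)$ as a sentinel gate. On the side of $a$, do the same with the sentinel $(-1,0)$.

A point $z\in c$ and a slope $\alpha$ define four \emph{test rays} from $z$. On each side there is an upper and a lower ray, whose slopes differ from $\alpha$ infinitesimally. A test ray misses every gate that is a point. We call $(z,\alpha)$ a \emph{solution} for $U$ if each upper ray passes above the first gate in its list that it misses, and each lower ray passes below the first gate that it misses.

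\begin{lemma}\label{lem:solution}
Every set $U$ has exactly one solution. If $U$ contains all kept pieces, then $\pi(a,b)$ crosses $c$ at $z$ with slope $\alpha$.
\end{lemma}
\begin{proof}
Let $z=(0,y)$, and consider the side of $b$. Let $[l_i,u_i]$ be the interval of slopes of the rays from $z$ that hit the $i$th gate, and let $\gamma_i(t)=\max\{l_i,\min\{u_i,t\}\}$. The last function $\gamma_j$ is constant. Put $f(y)=\gamma_1(\gamma_2(\cdots\gamma_j(0)\cdots))$. By induction on $j$, a ray of slope greater than $f(y)$ passes above the first gate that it misses, and a ray of smaller slope passes below it. All $l_i$ and $u_i$ are continuous and strictly decreasing in $y$, and hence so is $f$. The side of $a$ gives a strictly increasing function $g$ in the same way. The solutions are given by $\alpha=f(y)=g(y)$.

On each side, the first gate lies on the trapezoid that contains $c$. Comparing with the slopes of the top and bottom sides of this trapezoid, we get $f\le g$ at the top of $c$ and $f\ge g$ at its bottom. So there is exactly one solution.

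Now let $U$ contain all kept pieces, and let the path cross $c$ at $z$ with slope $\alpha$. Up to the first turn or $b$, the path is monotone in the abscissa, all its pieces are kept, and it meets their gates in order. Suppose that the upper ray passes below the first gate that it misses. The ray starts above the path, so it meets the path again at a point $z'$ before that gate. The segment $zz'$ hits all gates before $z'$. Since trapezoids are convex, it lies in $Q$ and shortens the path, a contradiction. The other three rays are symmetric.
\end{proof}

The \emph{witness} of a test ray is the piece or sentinel that owns the first gate it misses. Let $\varphi(U)$ consist of the solution for $U$ and its four witnesses. A kept piece $Z$ \emph{conflicts} with $\varphi(U)$ if some test ray misses a gate of $Z$ and $Z$ precedes the witness of that ray. Uniqueness of the solution gives the following properties.
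\begin{enumerate}
\item[(a)] No piece of $U$ conflicts with $\varphi(U)$.
\item[(b)] Adding pieces that do not conflict with $\varphi(U)$ does not change it.
\item[(c)] Removing pieces that are neither witnesses nor incident to $c$ does not change $\varphi(U)$.
\end{enumerate}
A test ray hits all gates of $Z$ if and only if it hits the entry cut and then runs inside $Z$ to the exit cut. So we can test for a conflict by ray shooting in $Z$, without knowing its gates.

The value of $\varphi$ for all kept pieces also gives the ends of the crossing edge, which are the two input points on its line. If $z$ is an end of $c$, this is the line of a known side of $Q$. Otherwise the relative interior of the edge avoids $\bd Q$. Then each end of the edge is an endpoint of the first gate missed by one of the test rays, and we find it by scanning the witnesses.

\paragraph{Sampling.}
We compute $\varphi(V)$ for a set $V$ of kept pieces by Clarkson's reweighting method~\cite{clarkson}, with parameters $\lambda\ge32$ and $t$. All pieces start with weight $1$. In one \emph{iteration}, we draw $t$ pieces independently in proportion to their weights, and add the two pieces incident to $c$ to get a set $U$. We compute $\varphi(U)$ and the pieces of $V$ that conflict with it. If there is none, then $\varphi(U)=\varphi(V)$ by (b), and we stop. The iteration \emph{succeeds} if the conflicting pieces have at most a $1/\lambda$ fraction of the total weight. In that case we multiply their weights by $\lambda$.

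\begin{lemma}\label{lem:clarkson}
An iteration fails with probability at most $4\lambda/t$. The process stops after $O(1+\log|V|/\log\lambda)$ successful iterations.
\end{lemma}
\begin{proof}
We use the argument of G\"artner and Welzl~\cite{gw}. The expected fraction of conflicting weight is the probability that one more draw conflicts with $\varphi(U)$. By (a), such a draw changes $\varphi$. By (c), at most four of the $t+1$ draws change $\varphi$ when they are left out. By symmetry, the expected fraction is at most $4/(t+1)$, and Markov's inequality gives the first claim.

Suppose that some piece conflicts with $\varphi(U)$. Then some witness of $\varphi(V)$ does. Otherwise, adding these witnesses to $U$ would give $\varphi(U)$ by (b) and $\varphi(V)$ by (c), and nothing in $V$ conflicts with $\varphi(V)$. So after $j$ successful iterations that do not stop the process, some witness of $\varphi(V)$ has weight at least $\lambda^{j/4}$. The total weight is at most $2^j|V|$. The second claim follows.
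\end{proof}

\begin{lemma}\label{lem:phi}
For a set $U$ of pieces of size at most $M$ each, we can compute $\varphi(U)$ in $O(M|U|\log|U|)$ expected time using $O(|U|+\log M)$ words.
\end{lemma}
\begin{proof}
We use reweighting with $\lambda=32$ and $t=256$, and test conflicts by scans. This takes $O(\log|U|)$ iterations in expectation. So it suffices to show a bound of $O(M)$ for $|U|\le258$.

If $M=O(1)$, we solve the problem directly. Otherwise we subdivide every piece of $U$ by Theorem~\ref{thm:subdivide} with a large constant $\kappa$. Let $V$ be the set of the new pieces that lie on the path and are kept. Passing from $U$ to $V$ inserts gates of two kinds. A gate of the first kind comes after a point gate, and it is irrelevant. A gate of the second kind is a chord of a trapezoid between two consecutive old gates, or between $c$ and the first gate. A ray that hits the earlier of the two and passes above or below the chord passes the later one on the same side. Hence $U$ and $V$ have the same solution, and the witnesses for $V$ lie in those for $U$.

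We compute $\varphi(V)$ by reweighting, again with $\lambda=32$ and $t=256$, and handle the samples recursively. The expected time satisfies $T(M)\le O(\log\kappa)\cdot T(O(M/\kappa))+O_\kappa(M)$. For large $\kappa$ it is $O(M)$.
\end{proof}

We can now handle many paths and cuts together. A \emph{crossing edge} of a path is an edge that crosses a cut; Oh and Ahn call it a w-edge.

\begin{lemma}\label{lem:cross}
Let $Q$ be subdivided by Theorem~\ref{thm:subdivide} with $k=r$. For $O(r)$ pairs of input points, we can compute all crossing edges of their shortest paths, in order, in $O(m+r^{O(1)})$ expected time using $O(r^{O(1)}+\log m)$ words.
\end{lemma}
\begin{proof}
There are $q=O(r^2)$ queries, each consisting of a pair and a cut that separates it. Subdivide every piece again with $k=r^6$. This gives $O(r^7)$ pieces of size $O(m/r^7+1)$. We run the reweighting processes of all queries on these pieces side by side, with $\lambda=r$ and $t=8\lambda q$. By Lemma~\ref{lem:clarkson}, an iteration succeeds for all queries at once with probability at least $1/2$, and $O(1)$ successful iterations suffice.

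In one iteration, computing the values $\varphi(U)$ takes $O(qt\log t\cdot(m/r^7+1))$ expected time by Lemma~\ref{lem:phi}, where $qt=O(r^5)$. To find the conflicts, we shoot all $4q$ test rays together in each piece by Lemma~\ref{lem:rays}. Both steps take $O(m+r^{O(1)})$ time.
\end{proof}

\subsection{Computing Shortest Paths and Shortest Path Trees}

\paragraph{The shortest path between two points.}
A subproblem asks for $\pi(a,b)$ in $Q$. We subdivide $Q$ with $k=r$ and compute the crossing edges by Lemma~\ref{lem:cross}. Removing them leaves subpaths between input points. Each subpath lies in one piece, and no piece is used twice. These subpaths are the new subproblems. If we solve them in order and report the crossing edges between them, the path is reported in order.

\paragraph{Junctions.}
The \emph{junction} of $a$ and $b$ with respect to $p$ is the last common vertex of $\pi(p,a)$ and $\pi(p,b)$. When we compute a junction, we also compute the edges of these two paths that are incident to it.

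\begin{lemma}\label{lem:junction}
We can compute the junctions of $O(r)$ pairs of input points with respect to an input point $p$ within the bounds of Lemma~\ref{lem:cross}.
\end{lemma}
\begin{proof}
Subdivide $Q$ and compute the crossing edges of all paths involved. For a pair $a,b$, let $u$ be the far end of the last crossing edge common to the two paths, or $p$ if there is none. Let $a'$ be the near end of the next crossing edge of $\pi(p,a)$, or $a$ if there is none. Define $b'$ in the same way. Then $u,a',b'$ lie in one piece, and the junction is that of $a'$ and $b'$ with respect to $u$. Each edge incident to it lies in this piece or is a known crossing edge.

We repeat this reduction inside the piece with a large constant in place of $r$, until the size is constant. The sizes decrease geometrically, so each pair costs $O(r+m/r)$ expected time.
\end{proof}

\paragraph{The shortest path tree.}
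A subproblem consists of $Q$, a vertex $p$ of $Q$ called its \emph{source}, and the parent of $p$ in the tree. The source is an input point, and the shortest paths from the root to the input points of $Q$ pass through it. We maintain that every vertex of $Q$ is an input point or is adjacent to one. If the root is interior to $P$, we start by splitting $P$ along the vertical chord through it. A vertex $v$ of $P$ may belong to several final subproblems. We report the edge to its parent in the one that contains the beginning of the edge of $P$ leaving $v$. Thus every edge of the tree is reported once.

We use the following facts on shortest path maps~\cite{ghlst}. For an input point $u\ne p$ of $Q$, prolong the last edge of $\pi(p,u)$ beyond $u$. If the prolongation enters the interior of $Q$, its portion up to $\bd Q$ is the \emph{window} of $u$. In this case let $D(u)$ be the subpolygon that the window cuts off on the side away from $p$. Otherwise let $D(u)=\{u\}$. Let $D(p)=Q$. The shortest path from $p$ to an input point passes through $u$ if and only if the point lies in $D(u)$. Since shortest paths are unique, a window neither crosses nor ends in another window or an edge of the tree.

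We mark $p$, every $\lceil m/r\rceil$th input point on $\bd Q$, and the first and last input point of each part. Let $z_0=p,z_1,\ldots,z_k$ be the marks in order. The boundary between two consecutive marks is a subchain of $\bd P$ of size $O(m/r)$, or it consists of at most three segments. Let $H$ be the tree formed by the paths $\pi(p,z_i)$, rooted at $p$. A vertex of $H$ is \emph{special} if it is a mark or has at least two children. There are $O(r)$ special vertices, and they have $O(r)$ children in total. We split $Q$ along the edges from the special vertices to their children, and along the windows of the special vertices and of their children.

\begin{lemma}
This is a splitting procedure for the shortest path tree.
\end{lemma}
\begin{proof}
For each vertex $u$ of $H$, the marks in $D(u)$ form an interval of $z_0,\ldots,z_k$. If $u$ is special and $v$ is a child of $u$, the interval of $v$ is a proper subinterval of that of $u$. So there are consecutive marks in $D(u)$ of which exactly one lies in $D(v)$. Their junction is $u$, and $uv$ lies on the path to one of them. Therefore Lemma~\ref{lem:junction}, applied to the pairs $(z_i,z_{i+1})$ and $(z_i,z_i)$, gives all special vertices and all edges of $H$ incident to them. Lemma~\ref{lem:rays} then gives the windows.

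The resulting subpolygons are of two kinds. First, let $u$ be special. Remove from $D(u)$ the regions $D(v)$ of its children $v$, and split the rest along the edges $uv$. Each subpolygon obtained in this way has source $u$. It is bounded by at most two segments from $u$ and one portion of $\bd Q$ with no mark in its interior.

Second, let $v$ be a child of a special vertex that is not special itself, and let $u'$ be the first special vertex below $v$. Removing $D(u')$ from $D(v)$ leaves a subpolygon with source $v$. All marks of $D(v)$ lie in $D(u')$. So this subpolygon is bounded by at most two windows and two portions of $\bd Q$ with no mark in their interiors.

In both cases the subpolygon has size $O(m/r)$, its number of parts is bounded by an absolute constant, and the parent of its source is known. Each new vertex is the far end of a window, so it is convex and adjacent to an input point. The total size is $m+O(r)$.
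\end{proof}

We apply Lemma~\ref{lem:recursion} with $r$ equal to the larger of $\lfloor(s/\log n)^{1/C}\rfloor$ and a sufficiently large constant. Together with Lemma~\ref{lem:det}, this gives the following theorem.

\begin{theorem}\label{thm:upper}
Let $\log n\le s\le n$. In a simple polygon with $n$ vertices, we can compute the shortest path between two points, the shortest path tree from a point, a triangulation, and the vertical decomposition in $O(n\log n/\log(2s/\log n))$ expected time using $O(s)$ words of workspace. For every fixed $\delta>0$, the last two can be computed in $O(n)$ deterministic time using $O(n^\delta)$ words.
\end{theorem}

For $s\ge\log^{1+\eps}n$, both $\log(2s/\log n)$ and $\log s+\log\log n$ are $\Theta(\log s)$. Combining Theorems~\ref{thm:lower} and~\ref{thm:upper}, we obtain our main result.

\begin{theorem}\label{thm:main}
Fix $\eps>0$, and let $\log^{1+\eps}n\le s\le n$. For each of the four problems of Theorem~\ref{thm:upper}, the optimal expected time of an $s$-workspace algorithm is $\Theta(n\log n/\log s)$.
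\end{theorem}

\section{Conclusion}
We determined the time-space trade-off for triangulation and shortest paths in a simple polygon for every workspace of at least $\log^{1+\eps}n$ words. Linear time needs a workspace of polynomial size, and any polynomial is enough. With a polylogarithmic workspace in this range, the optimal time is $\Theta(n\log n/\log\log n)$.

Three questions remain. The first is the exact complexity for smaller workspace, where our lower bound stays at $\Omega(n\log n/\log\log n)$. The second is whether the whole trade-off can be achieved deterministically. The third concerns problems with a short output, such as the length of the shortest path. Our lower bound relies on a long output and does not apply to them.

\begin{thebibliography}{99}\small
\bibitem{aldous} D.~Aldous. Minimization algorithms and random walk on the $d$-cube. \emph{Ann. Probab.} 11, 1983.
\bibitem{aronov} B.~Aronov, M.~Korman, S.~Pratt, A.~van Renssen, and M.~Roeloffzen. Time-space trade-offs for triangulating a simple polygon. In \emph{Proc. SWAT}, 2016. arXiv:1509.07669.
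\bibitem{abbkmrs} T.~Asano, K.~Buchin, M.~Buchin, M.~Korman, W.~Mulzer, G.~Rote, and A.~Schulz. Memory-constrained algorithms for simple polygons. \emph{Comput. Geom.} 46, 2013.
\bibitem{ak} T.~Asano and D.~Kirkpatrick. Time-space tradeoffs for all-nearest-larger-neighbors problems. In \emph{Proc. WADS}, 2013.
\bibitem{amrw} T.~Asano, W.~Mulzer, G.~Rote, and Y.~Wang. Constant-work-space algorithms for geometric problems. \emph{J. Comput. Geom.} 2, 2011.
\bibitem{survey} B.~Banyassady, M.~Korman, and W.~Mulzer. Geometric algorithms with limited workspace: A survey. arXiv:1806.05868, 2018.
\bibitem{stack} L.~Barba, M.~Korman, S.~Langerman, K.~Sadakane, and R.~I. Silveira. Space-time trade-offs for stack-based algorithms. \emph{Algorithmica} 72, 2015.
\bibitem{beame} P.~Beame. A general sequential time-space tradeoff for finding unique elements. \emph{SIAM J. Comput.} 20, 1991.
\bibitem{bc} A.~Borodin and S.~Cook. A time-space tradeoff for sorting on a general sequential model of computation. \emph{SIAM J. Comput.} 11, 1982.
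\bibitem{chan} T.~M. Chan. Geometric applications of a randomized optimization technique. \emph{Discrete Comput. Geom.} 22, 1999.
\bibitem{cc} T.~M. Chan and E.~Y. Chen. Multi-pass geometric algorithms. \emph{Discrete Comput. Geom.} 37, 2007.
\bibitem{chazelle} B.~Chazelle. Triangulating a simple polygon in linear time. \emph{Discrete Comput. Geom.} 6, 1991.
\bibitem{clarkson} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42, 1995.
\bibitem{di} J.~Dallant and J.~Iacono. Simple linear-time polygon triangulation. arXiv:2612.04591, 2026.
\bibitem{ec} I.~Z. Emiris and J.~F. Canny. A general approach to removing degeneracies. \emph{SIAM J. Comput.} 24, 1995.
\bibitem{fm} A.~Fournier and D.~Y. Montuno. Triangulating simple polygons and equivalent problems. \emph{ACM Trans. Graph.} 3, 1984.
\bibitem{gw} B.~G\"artner and E.~Welzl. A simple sampling lemma: Analysis and applications in geometric optimization. \emph{Discrete Comput. Geom.} 25, 2001.
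\bibitem{ghlst} L.~Guibas, J.~Hershberger, D.~Leven, M.~Sharir, and R.~E. Tarjan. Linear-time algorithms for visibility and shortest path problems inside triangulated simple polygons. \emph{Algorithmica} 2, 1987.
\bibitem{hp} S.~Har-Peled. Shortest path in a polygon using sublinear space. In \emph{Proc. SoCG}, 2015. arXiv:1412.0779.
\bibitem{kirk} D.~Kirkpatrick. Optimal search in planar subdivisions. \emph{SIAM J. Comput.} 12, 1983.
\bibitem{oa} E.~Oh and H.-K. Ahn. A new balanced subdivision of a simple polygon for time-space trade-off algorithms. arXiv:1709.09932, 2017.
\bibitem{pd} M.~P\u{a}tra\c{s}cu and E.~D. Demaine. Logarithmic lower bounds in the cell-probe model. \emph{SIAM J. Comput.} 35, 2006.
\end{thebibliography}
\end{document}
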